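\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{subsection}
\renewcommand{\theequation}{\thesubsection.\Alph{equation}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
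\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dv}{div}

\title{Finite dimensional motives and cyclic base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the finite dimensionality conjecture of Kimura and O'Sullivan for the pull back of the Legendre elliptic surface to any abelian cover of any cyclic cover of the projective line. The degrees and the branch loci of both covers are arbitrary. The proof realizes a large exterior power of the motive inside the motive of a moduli space of rank two difference equations, where it vanishes by linear algebra.
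\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
A Chow motive is \emph{finite dimensional} if it is the sum of a motive with a vanishing exterior power and a motive with a vanishing symmetric power. Kimura and O'Sullivan conjecture that every Chow motive has this property \cite{Kim05,And05}. For a surface the conjecture implies that a self-correspondence which kills the holomorphic two-forms is nilpotent on the Albanese kernel. In this article we prove the conjecture for a class of non-isotrivial elliptic surfaces in which the geometric genus, the degree of the $j$-map and the number of moduli are all unbounded.

Kimura proved the conjecture for curves, and hence for all motives of abelian type. The proofs for surfaces that we know of in the literature proceed by showing that the motive is of abelian type. They cover surfaces with $p_g=0$ (see \cite{BKL76} for elliptic surfaces and the preprint \cite{OAI26} in general), K3 surfaces of Picard number at least $19$ \cite{Ped12}, and further families of K3 surfaces \cite{BL23,FF26,Gu26}. This approach is limited by Hodge theory. When $p_g\ge 2$ and the Hodge group is a full special orthogonal group, the motive is not of abelian type \cite[\S 7]{Del72}. Many of the surfaces treated here are of this kind (see \ref{rem:nonabelian}).

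\subsection{}
For a smooth projective complex curve $T$ and a non-constant function $\lambda:T\to\PP^1$, let $S_T$ be the relatively minimal elliptic surface over $T$ with equation
\[
w^2=u(u-1)(u-\lambda).
\]

\begin{theorem*}[See \ref{main}]
Suppose that $\lambda$ factors as $T\to Y\to \PP^1$, where $Y\to\PP^1$ is a cyclic cover and $T\to Y$ is an abelian cover. Then the Chow motive of $S_T$ is finite dimensional, and so is that of every smooth projective surface rationally dominated by $S_T$.
\end{theorem*}

The covers may be ramified anywhere, including over $0$, $1$ and $\infty$. Here are some cases to which this applies.

\begin{corollary*}[See \ref{examples}]
The following surfaces have finite dimensional motive:
\begin{enumerate}
\item all quadratic twists of $S_Y$, for any cyclic cover $Y\to \PP^1$;
\item $S_T$, when $\lambda$ has degree at most $3$, or has prime degree and solvable monodromy, or is a Chebyshev or a Latt\`es map;
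\item the elliptic modular surface of level $16$.
\end{enumerate}
\end{corollary*}

Every non-isotrivial elliptic surface is dominated by some $S_T$. We do not prove the conjecture for arbitrary $\lambda$, and \ref{rem:limits} explains where our hypothesis enters.

\subsection{}
The proof is a geometric form of two arguments from the theory of automorphic forms. Let $E$ be the relative $h^1$ of the Legendre family, pulled back to $Y$, and let $L$ be the motive of a character of the Galois group of $T\to Y$. The $d$-th exterior power of the cohomology of $E\otimes L$ plays the role of the $d$-th coefficient of an $L$-function. We want it to vanish for large $d$, that is, we want the $L$-function to be a polynomial.

The first argument is that of Godement and Jacquet \cite{GJ72}. A coefficient of a standard $L$-function is a sum over homomorphisms $\phi$ between two vector bundles, and it vanishes because the $\phi$ fill out a vector space. The corresponding vanishing statements for $\ell$-adic sheaves are central to \cite{Dri83,FGV02}. The second argument is cyclic base change by the twisted trace formula, due to Saito, Shintani and Langlands \cite{Sai75,Lan80}. If $\sigma$ generates the Galois group of $Y\to\PP^1$, the twisted trace counts rank two bundles $\cV$ on $Y$ with a modification $\phi$ from $\sigma^*\cV$ to $\cV$. We form the moduli space $\cM$ of such pairs. Its untwisted versions are the spaces of multiplicative Higgs bundles of \cite{HM02,FN11}.

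The space $\cM$ is proper over a space of spectral curves, and by Tsen's theorem it dominates their relative Jacobian. On the other hand, a point of a Legendre curve can be written as a $2\times 2$ polynomial matrix. Multiplying $d$ such matrices shows that a product of $d$ Legendre curves dominates the same Jacobian. This product formula is close in spirit to those of \cite{Kon09,GMRS21}.

We thus get a correspondence between the product of elliptic curves and $\cM$, and all that we compute about it is its effect on one holomorphic form. This is enough because the motive to be split off is fibrewise of abelian type, so that its endomorphisms can be tested on realizations. That use of conservativity is due to Wildeshaus \cite{Wil18}, and we apply it one point of the base at a time, as in Vaish \cite{Vai18}. No finiteness property of the motive of $\cM$ is required.

\subsection{Outline}
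In \S\ref{sec:motives} we list the facts about motivic sheaves that are used. In \S\ref{sec:legendre} and \S\ref{sec:matrices} we describe the Legendre family by matrices and prove the product formula \ref{product}. The space $\cM$ is constructed in \S\ref{sec:moduli}, and the vanishing statement \ref{vanishing} is proved in \S\ref{sec:vanishing}. In \S\ref{sec:comparison} we compare $\cM$ with a product of elliptic curves, which gives the technical form \ref{wedge} of the main result. We pass to projective surfaces in \S\ref{sec:surfaces}.

\subsection{Notation}
The base field is $\C$, and motives have coefficients in $\ov\Q$. Covers of curves are connected and may be ramified. The coordinate on $\PP^1$ is $x$, and $\Pol_d$ is the space of polynomials in $x$ of degree at most $d$. The $d$-th symmetric power of a curve $U$ is $U^{(d)}$, and $\sym:U^d\to U^{(d)}$ is the quotient map. We write $j$ for a fixed open immersion of curves and for all the open immersions that it induces.

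\section{Preliminaries}

\subsection{Motivic sheaves}\label{sec:motives}

\begin{para}\label{facts}
For an algebraic stack $X$ of finite type, let $DM(X)$ be the category of \'etale motivic sheaves, with unit $1_X$. See \cite{Ayo14,CD19} for schemes and \cite[Appendix A]{Kha19} for stacks. If $a$ is the structure morphism of $X$, we put $h_c(X,A)=a_!A$ and $h(X)=a_*1_X$. Chow motives form a full subcategory $CHM$ of $DM(\Spec\C)$, and $\LL=1(-1)[-2]$. We use the following facts.
\begin{enumerate}
\item The six operations exist and satisfy localization, base change and purity. In particular, a morphism $q$ between smooth separated algebraic spaces of the same pure dimension has a trace map $q_!1\to 1$.
\item A constructible object vanishes if its pull backs to all geometric points vanish \cite[Proposition 3.24]{Ayo14}.
\item The functors $f_!$ and $f_*$ commute with external tensor products \cite{JY21}.
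\item The Betti and $\ell$-adic realizations commute with the six operations on constructible objects.
\item There is an exact symmetric monoidal functor $W$, the weight complex, from constructible objects of $DM(\Spec\C)$ to $K^b(CHM)$, which is the identity on $CHM$ \cite{Bon10,Aok20}.
\end{enumerate}
For $j:\Gm\to\A^1$, homotopy invariance says that $j_!1$ has no cohomology. Dually,
\begin{equation}\label{eq:line}
h_c(\A^1,j_*1)=0.
\end{equation}
\end{para}

\begin{para}\label{kimura}
By \cite{Kim05}, finite dimensional motives are closed under sums, summands and tensor products, and they include the motives of curves and abelian varieties. A homologically trivial endomorphism of a finite dimensional motive is nilpotent \cite[Proposition 7.5]{Kim05}. By the blow-up formula, a smooth projective surface which is rationally dominated by a surface with finite dimensional motive has finite dimensional motive.
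\end{para}

\begin{lemma}[Conservativity]\label{conservative}
Let $X$ be a variety and let $A\in DM(X)$ be constructible. Assume that at every geometric point $A$ is a summand of a finite sum of motives of abelian varieties. If an endomorphism $\theta$ of $A$ acts on the Betti cohomology sheaves by a scalar $c\neq 0$, then $\theta$ is invertible.
\end{lemma}
\begin{proof}
By comparison, $\theta-c$ also kills the $\ell$-adic cohomology sheaves. Hence at every geometric point it is homologically trivial, and so nilpotent by \ref{kimura}. The cone of $\theta$ therefore vanishes at every geometric point, and we apply \ref{facts}(2).
\end{proof}

\subsection{The Legendre family}\label{sec:legendre}

\begin{para}\label{affinemodel}
For $t\in\A^1-\{1\}$, let $F_t\subset\A^3$ be the curve
\[
ps=-t,\qquad q(s-p-q)=1.
\]
Let $\widehat F_t\subset\PP^3$ be its projective closure, an intersection of two quadrics, and let $\iota$ be the involution $(p,q,s)\mapsto(-p,-q,-s)$. In the plane at infinity the two conics meet transversally in four points, which do not depend on $t$. So the complement of the family $F$ in the family $\widehat F$ consists of four sections. They are fixed by $\iota$, and the family is smooth along them, also at $t=0$.

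For $t\ne0,1$ the substitution $u=-p/q$, $w=(u-t)/q$ identifies $\widehat F_t$ with the elliptic curve $w^2=u(u-1)(u-t)$. It identifies $\iota$ with $-1$, and $F_t$ with the complement of the $2$-torsion.
\end{para}

\begin{para}
Let $\ov U$ be a smooth curve with a non-constant map to $\A^1-\{1\}$, and let $j:U\to\ov U$ be the complement of the preimage of $0$. Write $\rho$ and $\widehat\rho$ for the projections of the pull backs of $F$ and $\widehat F$. A superscript ``$-$'' denotes the part on which $\iota$ acts by $-1$. Put
\[
E=(\widehat\rho_*1_{\widehat F_U})^-\in DM(U).
\]
Its realization is a rank two local system placed in degree $1$. The monodromy group has finite index in $SL_2(\Z)$, so this local system is absolutely irreducible.
\end{para}

\begin{lemma}\label{clean}
The natural maps give $(\rho_!1_{F_U})^-=E=(\rho_*1_{F_U})^-$ on $U$, and $(\rho_!j_*1_{F_U})^-=j_*E$ on $\ov U$.
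\end{lemma}
\begin{proof}
Near the four sections at infinity, $j_*1_{\widehat F_U}$ is the pull back of $j_*1_U$, by smooth base change. So $\iota$ acts trivially on its restriction to these sections. By localization and properness,
\[
(\rho_!j_*1_{F_U})^-=(\widehat\rho_*j_*1_{\widehat F_U})^-=j_*E.
\]
Restricting to $U$ gives the first equality, and the second is its dual.
\end{proof}

\subsection{Polynomial matrices}\label{sec:matrices}

\begin{definition}\label{def:R}
For $d\ge1$, let $R_d$ be the space of matrices $\gamma=\left(\begin{smallmatrix}p&q\\ r&s\end{smallmatrix}\right)$ over $\C[x]$ such that
\[
2\deg p\le d,\quad 2\deg s\le d,\quad 2\deg q\le d-1,\quad 2\deg r\le d+1,
\]
the matrix $\gamma(0)$ preserves the line $\C\binom10$, and $\gamma(1)$ preserves the line $\C\binom11$.

We have $\dim R_d=2d+1$, $R_d\subset R_{d+1}$, $R_dR_e\subset R_{d+e}$ and $\det R_d\subset\Pol_d$. Fix translation invariant volume forms on these vector spaces. Dividing $\vol_{R_d}$ by $\det^*\vol_{\Pol_d}$ gives a $d$-form $\Omega_d$ along the fibres of $\det:R_d\to\Pol_d$, defined where this map is smooth.
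\end{definition}

\begin{para}\label{R1}
The elements of $R_1$ are the matrices
\[
v=\begin{pmatrix}p&q\\(p+q-s)x&s\end{pmatrix},\qquad \det v=ps+q(s-p-q)x,
\]
with $p,q,s\in\C$. Thus $F_t=\{v\in R_1\mid\det v=x-t\}$. For $t\ne0,1$ the form $\Omega_1$ is the residue form of the intersection of two quadrics $\widehat F_t$, so it is a non-zero holomorphic differential. For such $t$ the quadratic form $v\mapsto\det v(t)$ on $R_1$ is non-degenerate.
\end{para}

\begin{proposition}[Product formula]\label{product}
The multiplication map $R_1^d\to R_d$ is dominant. For general $t_1,\dots,t_d$ it induces a generically \'etale map
\[
F_{t_1}\times\dots\times F_{t_d}\longrightarrow\{\gamma\in R_d\mid\det\gamma=\textstyle\prod_i(x-t_i)\},
\]
which pulls $\Omega_d$ back to $c\,\Omega_1\boxtimes\dots\boxtimes\Omega_1$. The constant $c\ne0$ does not depend on the $t_i$.
\end{proposition}
\begin{proof}
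By induction it is enough to treat, for $d\ge 2$, the multiplication $\mu:R_{d-1}\times R_1\to R_d$. It lies over the multiplication $\ov\mu:\Pol_{d-1}\times\Pol_1\to\Pol_d$. Let $\xi$ be the vector field of the action $(\gamma,v)\mapsto(\kappa^{-1}\gamma,\kappa v)$ of $\Gm$, and let $\ov\xi$ be its image on $\Pol_{d-1}\times\Pol_1$. Both maps are invariant, so
\[
\mu^*\vol=J\cdot i_\xi(\vol\wedge\vol),\qquad \ov\mu^*\vol=c'\Res\cdot i_{\ov\xi}(\vol\wedge\vol).
\]
Here $\Res$ is the resultant, $c'\ne0$, and $J(\gamma,v)$ is a polynomial of bidegree $(2,2d-2)$. We claim that $J$ is a non-zero constant multiple of $\Res(\det\gamma,\det v)$, which has the same bidegree.

Fix a general $v$ and let $t$ be the root of $\det v$. Suppose that $\det\gamma(t)\ne0$ and that $(\gamma',v')$ is in the kernel of $d\mu$, so that $\gamma'v+\gamma v'=0$. Then $v'(t)$ kills the kernel of $v(t)$. So the span of $v$ and $v'$ is isotropic for a non-degenerate ternary form, and $v'\in\C v$. It follows that the kernel of $d\mu$ is spanned by $\xi$, and $J(\gamma,v)\ne0$. In particular $\mu$ is dominant.

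The quadratic form $\gamma\mapsto\det\gamma(t)$ on $R_{d-1}$ is irreducible, since it has rank at least $3$. We have shown that its zero set contains that of the quadratic form $J(\cdot,v)$, so the two are proportional. Therefore $J/\Res$ is a rational function of $v$ alone, homogeneous of degree $0$. It is regular wherever $\det v\neq0$, because there $\Res(\det\gamma,\det v)$ is non-zero for some $\gamma$. The locus $\det v=0$ has codimension two, so the function is constant. This proves the claim.

Now restrict the two displayed identities to the hypersurfaces where $\det v$ is monic, which are transversal to $\xi$ and $\ov\xi$. Dividing the first by the second shows that $\mu^*\Omega_d$ is a non-zero constant multiple of $\Omega_{d-1}\boxtimes\Omega_1$.
\end{proof}

\begin{lemma}\label{generic}
Let $d=2h+1$. For general $\gamma\in R_d$, the discriminant $(\tr\gamma)^2-4\det\gamma$ has $d$ distinct roots, all different from $0$ and $1$.
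\end{lemma}
\begin{proof}
One example suffices. Take general polynomials $q$ and $r$ of degrees $h$ and $h+1$ with $r(0)=0$, and solve $1+\kappa q(1)=\kappa^{-1}r(1)$. The matrix $\left(\begin{smallmatrix}1&\kappa q\\ \kappa^{-1}r&0\end{smallmatrix}\right)$ lies in $R_d$ and has discriminant $1+4qr$.
\end{proof}

\begin{para}
Let $V$ be a two dimensional vector space over a discretely valued field with uniformizer $\varpi$. A \emph{chain} in $V$ is a strictly increasing sequence of lattices $(\Lambda_i)_{i\in\Z}$ with $\Lambda_{i-2}=\varpi\Lambda_i$. Up to renumbering, chains are the edges of the tree of lattices modulo homothety. A map \emph{shifts the chain by $d$} if it carries each $\Lambda_i$ into $\Lambda_{i+d}$. The trace of such a linear map has a pole of order at most $d/2$. The degree conditions in \ref{def:R} say that $\gamma$ shifts by $d$ the chain at $x=\infty$ with $\Lambda_0=\cO\oplus\cO$ and $\Lambda_1=\cO\oplus x\cO$.
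\end{para}

\begin{lemma}\label{tree}
Let $\psi$ be a bijection of $V$, semilinear for an automorphism of the field which preserves the valuation. Assume that a positive power of $\psi$ fixes a lattice up to homothety, and that $\psi$ enlarges lattices by an odd index $d$, counted as a length. Then $\psi$ shifts some chain by $d$, and this chain is unique up to renumbering.
\end{lemma}
\begin{proof}
As $\psi$ has a finite orbit on the tree, it fixes a vertex or the midpoint of an edge. Since $d$ is odd, it exchanges the two classes of vertices and fixes none. If it fixed two midpoints, it would fix the vertices between them.
\end{proof}

\section{Main results}

\subsection{Difference bundles}\label{sec:moduli}

\begin{para}\label{setup}
Until \S\ref{sec:surfaces} we fix a cyclic cover $\pi:Y\to\PP^1$ of degree $m$ and genus $g$, and a generator $\sigma$ of its Galois group. Put $Q=\pi^{-1}\{0,1,\infty\}$, and choose points $o$, $o_1$, $o_\infty$ above $0$, $1$, $\infty$. Let $Z\subset Y$ be a finite set which contains $Q-\{o\}$ but not $o$, and put
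\[
\ov U=Y-Z,\qquad U=\ov U-\{o\},\qquad j:U\to\ov U.
\]
We also fix an odd integer
\begin{equation}\label{eq:bound}
d=2h+1>4g+2|Z|.
\end{equation}

A \emph{parabolic bundle} is a rank two vector bundle $\cV$ on $Y$ with a line $\ell_y$ in the fibre at each $y\in Q$. Equivalently, it has at each $y\in Q$ a chain whose term $\Lambda_0$ is given by $\cV$. A \emph{parabolic map} is a map of bundles which respects the lines. Let $\cV\langle d\rangle$ be the parabolic bundle obtained by moving $d$ steps up the chain at $o_\infty$. It has degree $\deg\cV+d$ and contains $\cV(ho_\infty)$.
\end{para}

\begin{definition}
A \emph{difference bundle} is a parabolic bundle $\cV$ with a parabolic map
\[
\phi:\sigma^*\cV\longrightarrow\cV\langle d\rangle
\]
which is an isomorphism at every point of $Z$. The divisor of $\det\phi$ is a point $D\in\ov U^{(d)}$.
\end{definition}

\begin{para}\label{simple}
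Consider a difference bundle over a field $k\supset\C$, and let $V$ be its space of rational sections. Then $v\mapsto\phi(\sigma^*v)$ is a semilinear bijection of $V$, which we also call $\phi$. The map $\gamma=\phi^m$ is linear and commutes with $\phi$. Hence its characteristic polynomial
\[
z^2-a(x)z+n(x)
\]
has coefficients in $k[x]$. The divisor of zeros of $n$ is $\pi_*D$, so $\deg n=d$. If $e$ is the ramification index of $\pi$ at $\infty$, then $\gamma$ shifts the chain at $o_\infty$ by $de$, so $\deg a\le h$.

The discriminant $a^2-4n$ has odd degree, so the characteristic polynomial has no root in $k(x)$. On a $\phi$-stable line of $V$ the eigenvalue of $\gamma$ would be a norm, and so would lie in $k(x)$. We conclude that \emph{$(V,\phi)$ is simple}.
\end{para}

\begin{definition}
Let $\Bun$ be the stack of parabolic bundles with $0\le\deg\cV<2m$, together with a trivialization of the line $\ell_{o_1}$. Let $\ov\cM\to\Bun$ classify the maps $\phi$ which make $\cV$ a difference bundle with $n$ monic. Put $\ov B=\ov U^{(d)}\times\Pol_h$. We have morphisms
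\[
\ov\cM\xrightarrow{\ \ov f\ }\ov B\xrightarrow{\ \ov b\ }\ov U^{(d)},\qquad \ov f(\cV,\phi)=(D,a).
\]
Their restrictions over $U^{(d)}$ are written $\cM\xrightarrow{f}B\xrightarrow{b}U^{(d)}$.

At the point $o$, the map $\phi$ induces a map $\phi'$ between the marked lines and a map $\phi''$ between the quotient lines. These are sections of line bundles on $\ov\cM$, and $\cM$ is the locus $\phi'\phi''\ne0$.
\end{definition}

\begin{proposition}\label{proper}
The stack $\ov\cM$ is a separated algebraic space of finite type, and $\ov f$ is proper.
\end{proposition}
\begin{proof}
Let $\mathcal N\subset\cV$ be a line subbundle. By \ref{simple}, $\sigma^*\mathcal N$ maps non-trivially to the quotient of $\cV\langle d\rangle$ by the saturation of $\mathcal N$. Hence $2\deg\mathcal N\le\deg\cV+d$. So the bundles that occur form a bounded family, and $\ov\cM$ is of finite type. Over an algebraically closed field, the endomorphisms of a difference bundle form a finite dimensional division algebra, and so are scalars. The trivialization of $\ell_{o_1}$ removes the scalar automorphisms. Thus $\ov\cM$ is an algebraic space.

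We check the valuative criterion in the manner of Langton \cite{Lgt75}. Let $R$ be a discrete valuation ring over $\C$. Suppose given a point of $\ov\cM$ over its fraction field whose image $(D,a)$ extends over $R$. Let $O$ be the local ring of $Y_R$ at the generic point of the special fibre. Then $a\in O$, and $n$ is a unit of $O$ because it is monic. For any $O$-lattice $\Lambda'\subset V$, the lattice $\Lambda=\sum_{0\le i<2m}\phi^i\Lambda'$ is stable under $\phi$, since $\phi^{2m}=a\phi^m-n$. As $\det\gamma$ is a unit, $\phi\Lambda=\Lambda$.

The scheme $Y_R$ is regular of dimension two. So a bundle on the generic fibre with rational sections $V$ has a unique extension to a bundle on $Y_R$ with stalk $\Lambda$. Apply this to $\cV$ and to all its modifications along the chains. The quotient of two successive extensions has projective dimension one, and is therefore flat over $R$. Hence the parabolic structure extends, and so does $\phi$. The section $\det\phi$ does not vanish on the whole special fibre. Its divisor is thus the given divisor $D$ over $R$, which avoids $Z$.

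Any extension arises in this way from a lattice with $\phi\Lambda=\Lambda$. The reduction of $\Lambda$ is simple by \ref{simple}, so $\Lambda$ is unique up to a power of the uniformizer of $R$. For exactly one power the trivialization of $\ell_{o_1}$ extends. This gives both existence and uniqueness.
\end{proof}

\begin{proposition}\label{smooth}
The space $\ov\cM$ is smooth of pure dimension $2d$, and $(\phi',\phi''):\ov\cM\to[\A^1/\Gm]^2$ is a smooth morphism.
\end{proposition}
\begin{proof}
We have to show that $\ov\cM$ and the zero schemes of $\phi'$, of $\phi''$, and of both, are smooth of dimension $2d-c$, where $c\in\{0,1,2\}$ is the number of equations.

Let $\mathcal A$ be the sheaf of parabolic endomorphisms of $\cV$. Let $\cH$ be the sheaf of parabolic maps $\sigma^*\cV\to\cV\langle d\rangle$ which satisfy the $c$ equations at $o$. We first drop the condition that $n$ is monic. Locally on the smooth stack $\Bun$, represent $R\Gamma(Y,\cH)$ by a complex of vector bundles $K^0\to K^1$. The space of pairs $(\cV,\phi)$ is then open in the zero scheme of the resulting section of $K^1$ on the total space of $K^0$. The cokernel of the differential of this section is that of
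\[
H^1(Y,\mathcal A)\longrightarrow H^1(Y,\cH),\qquad \xi\longmapsto\xi\phi-\phi\,\sigma^*\xi.
\]
We claim that this map is surjective.

By Serre duality, a linear form on its cokernel is given by a map $\tau:\cV\langle d\rangle\to\sigma^*\cV\otimes K_Y(Q)$ with $\sigma^*(\phi\tau)=\tau\phi$. Trivialize $K_Y$ generically by the invariant form $dx$. The equation then says that $\phi\tau$ is an endomorphism of $(V,\phi)$. Now $\det\tau$ is a section of a line bundle of degree $4g-4+2|Q|-d$, which is negative by \eqref{eq:bound}. So $\phi\tau$ is not invertible, and $\tau=0$ by \ref{simple}. This proves the claim.

The space of pairs is therefore smooth of dimension $\chi(\cH)-\chi(\mathcal A)+1=2d-c+1$. Multiplying $\phi$ by a scalar $\kappa$ multiplies $n$ by $\kappa^{2m}$. Hence the condition that $n$ is monic defines a smooth hypersurface.
\end{proof}

\subsection{A vanishing theorem}\label{sec:vanishing}
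Put
\[
\cK=(\ov b\,\ov f)_!\,j_*1_\cM\in DM(\ov U^{(d)}).
\]

\begin{proposition}\label{vanishing}
Let $A\in DM(\ov U^{(d)})$ be a summand of the motive of a finite \'etale cover. Then $h_c(\ov U^{(d)},\cK\otimes A)=0$.
\end{proposition}
\begin{proof}
The motive in question is $h_c(\ov\cM,j_*1\otimes A)$, where $A$ also denotes its pull back. By \ref{smooth} and \ref{facts}(3),
\[
j_*1_\cM=\phi'^*G\otimes\phi''^*G,
\]
where $G\in DM([\A^1/\Gm])$ is the direct image of the unit from the open point. We show that the $!$-direct image of $j_*1\otimes A$ to $\Bun$ vanishes. By base change and \ref{facts}(2), it suffices to treat the fibre $\Phi$ over a geometric point $\cV$. This fibre is a locally closed subscheme of the vector space of parabolic maps $\sigma^*\cV\to\cV\langle d\rangle$. The conditions defining it involve only the values of $\phi$ at the points of $Z$.

Let $\mathcal N\subset\cV$ be a line subbundle of maximal degree. The bundle $\sigma^*\cV$ has no line subbundle of larger degree, and $h-|Z|-1>2g-2$ by \eqref{eq:bound}. So Serre duality gives
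\[
H^1\big(Y,\mathcal Hom(\sigma^*\cV,\mathcal N)(ho_\infty-Z-o)\big)=0.
\]
Hence there is a map $\delta:\sigma^*\cV\to\mathcal N(ho_\infty-Z)\subset\cV\langle d\rangle(-Z)$ with any prescribed value $(\sigma^*\cV)_o\to\mathcal N_o$ at $o$. If $\mathcal N_o=\ell_o$, choose this value to be non-zero on the marked line of $(\sigma^*\cV)_o$. Otherwise choose it to have the marked line as its kernel. In both cases $\delta$ is parabolic, and exactly one of $\delta'$, $\delta''$ is non-zero.

Since $\delta$ vanishes on $Z$, the scheme $\Phi$ is stable under translation by multiples of $\delta$. So $\Phi\cong\Phi_0\times\A^1$. On each geometric fibre of $\Phi\to\Phi_0$, one of $\phi'$, $\phi''$ is an affine coordinate and the other is constant. The motive $A$ is constant there too, because the affine line is simply connected. By \eqref{eq:line}, the $!$-direct image to $\Phi_0$ vanishes.
\end{proof}

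\subsection{Comparison with a product of elliptic curves}\label{sec:comparison}

\begin{para}\label{P}
Let $\ov P=(F_{\ov U})^d$ and $P=(F_U)^d$, the products being taken over $\C$. The variety $P$ is smooth and irreducible of dimension $2d$. By \ref{R1}, a point of $\ov P$ is a sequence of pairs $(y_i,v_i)$ with $y_i\in\ov U$, $v_i\in R_1$ and $\det v_i=x-\pi(y_i)$. Define
\[
\ov\nu:\ov P\to\ov B,\qquad (y_i,v_i)_i\mapsto\Big(\sum y_i,\ \tr(v_1\cdots v_d)\Big),
\]
and let $\nu:P\to B$ be its restriction.

The group $\{\pm1\}^d\rtimes\mathfrak S_d$ acts on $\ov P$ over $\ov U^{(d)}$. Let $\varepsilon$ be the character given by the product of the $d$ signs and the sign of the permutation. Let $E^{[d]}\in DM(U^{(d)})$ be the part of $\sym_*E^{\boxtimes d}$ on which $\mathfrak S_d$ acts by the sign. By \ref{clean} and \ref{facts}(3),
\begin{equation}\label{eq:parts}
\big((b\nu)_!1_P\big)^\varepsilon=E^{[d]}=\big((b\nu)_*1_P\big)^\varepsilon,\qquad \big((\ov b\,\ov\nu)_!\,j_*1_P\big)^\varepsilon=j_*E^{[d]}.
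\end{equation}
We write $\omega=\Omega_1\boxtimes\dots\boxtimes\Omega_1$. This $d$-form along the fibres of $P\to U^d$ transforms by $\varepsilon$.
\end{para}

\begin{para}[Spectral curves]
A point $(D,a)\in B$ determines the monic polynomial $n$ with zeros $\pi_*D$, and the affine curve
\[
\Sigma:\ z^2-a(x)z+n(x)=0.
\]
Let $\widetilde B\to B$ be the degree four cover which chooses a point of $\Sigma$ above $x=0$ and one above $x=1$. The two chosen values of $z$ determine $a(0)$ and $a(1)$. So $\widetilde B\cong U^{(d)}\times\Gm^2\times\A^{h-1}$ is irreducible.

Over a dense open subset of $\widetilde B$, the curve $\Sigma$ is smooth of genus $h$, with one point at infinity, and is \'etale over $x=0$ and $x=1$. Its Picard group is the Jacobian of its completion. Let $\cJ$ be the total space of this family of Jacobians. It is irreducible of dimension $d+(h+1)+h=2d$.

We define rational maps over $B$,
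\[
P\overset{\alpha}{\dashrightarrow}\cJ\overset{\beta}{\dashleftarrow}\cM,
\]
using the classical dictionary between matrices and line bundles (see \cite[Chapter IIIa]{Mum84}). For a point of $P$ put $\gamma=v_1\cdots v_d\in R_d$. Its eigenvalues on the two lines in \ref{def:R} give a point of $\widetilde B$. Letting $z$ act as $\gamma$ makes $\C[x]^2$ a line bundle on $\Sigma$. By \ref{product} and \ref{generic} this defines $\alpha$ on a dense open subset.

For a point of $\cM$ put $\gamma=\phi^m$. Its eigenvalues on $\ell_o$ and $\ell_{o_1}$ give a point of $\widetilde B$. The restriction of $\pi_*\cV$ to $\A^1$ becomes a vector bundle of rank $m$ on $\Sigma$, and we take its determinant. This defines $\beta$ on the open part of $\cM$ lying over the chosen open subset of $\widetilde B$.
\end{para}

\begin{lemma}\label{alpha}
The map $\alpha$ is dominant. There is a non-zero rational $d$-form $\Omega$ along the fibres of $\cJ\to U^{(d)}$ with $\alpha^*\Omega=\omega$.
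\end{lemma}
\begin{proof}
Let $P'$ be the closure of the image of $P$ in $U^{(d)}\times R_d$. By \ref{product}, $P\to P'$ is generically finite and $\omega$ is the pull back of a constant multiple of $\Omega_d$. The map $\alpha$ factors through $P'$, and $\dim P'=\dim\cJ$. So it is enough to show that $P'\dashrightarrow\cJ$ is generically injective.

Suppose that $\gamma$ and $\gamma'$ have the same image. They are then conjugate under an element $\eta\in GL_2(\C[x])$. By the uniqueness in \ref{tree}, $\eta$ preserves the chain at infinity. It does not renumber this chain, since $\det\eta$ is constant. Hence $\eta$ is a constant matrix preserving $\C\binom01$. It also preserves $\C\binom10$ and $\C\binom11$, which are the eigenlines of the chosen simple eigenvalues at $x=0$ and $x=1$. So $\eta$ is scalar and $\gamma=\gamma'$.
\end{proof}

\begin{lemma}\label{beta}
Some connected component of $\cM$ dominates $\cJ$ under $\beta$.
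\end{lemma}
\begin{proof}
We work over an algebraic closure $k$ of the function field of $\widetilde B$, and show that every line bundle on $\Sigma$ is in the image of $\beta$. Write $D=\sum y_i$.

The covers $\Sigma$ and $Y$ of the affine line have disjoint branch loci. So $\Sigma'=\Sigma\times_{\PP^1}Y$ is a smooth connected affine curve, cyclic of degree $m$ over $\Sigma$. The function $z$ has simple zeros on $\Sigma$ at the points $(\pi(y_i),0)$. Let $D'$ be the sum of their lifts $(y_i,0)\in\Sigma'$.

By Tsen's theorem, $z$ is the norm of a function $\zeta\in k(\Sigma')$. The divisor $\dv(\zeta)-D'$ has zero push forward to $\Sigma$. Its coefficients thus add up to zero on each orbit of $\sigma$, and we can write
\[
\dv(\zeta)-D'=\mathfrak a-\sigma^*\mathfrak a
\]
for a divisor $\mathfrak a$ on $\Sigma'$. Take $V=k(\Sigma')$ and $\phi(v)=\zeta\,\sigma^*v$, so that $\phi^m=z$. On $Y-\pi^{-1}(\infty)$ let $\cV$ be the direct image of $\cO_{\Sigma'}(-\mathfrak a)$. The image of $\phi$ is $\cO_{\Sigma'}(-\mathfrak a-D')$, so there $\det\phi$ has divisor $D$. At the points above $0$ and $1$ we mark the eigenlines of $z$ for the chosen eigenvalues. They are respected by $\phi$, which commutes with $z$.

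It remains to extend over infinity. Let $e$ be the ramification index there. The map $\psi=\phi^{m/e}$ is semilinear for an automorphism fixing $o_\infty$, and $\psi^e=z$. The function $z^2/x^d$ is a unit at infinity, so $\psi^{2e}$ fixes a lattice at $o_\infty$ up to homothety. Since $n$ has a pole of order $de$ at $o_\infty$, the map $\psi$ enlarges lattices by the index $d$. By \ref{tree} it shifts some chain at $o_\infty$ by $d$. Transport this chain to the other points above $\infty$ by $\phi^i$, for $0<i<m/e$. We obtain a difference bundle. Twisting by a power of $\pi^*\cO(\infty)$ puts its degree in the required range, and gives a point of $\cM$.

Adding to $\mathfrak a$ the pull back of a divisor $\mathfrak c$ on $\Sigma$ changes the image under $\beta$ by $-m\mathfrak c$. The Picard group of $\Sigma$ is divisible, so every class occurs.
\end{proof}

\begin{proposition}\label{summand}
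The motive $j_*E^{[d]}$ is a direct summand of $\cK$.
\end{proposition}
\begin{proof}
By \ref{smooth}, \ref{alpha} and \ref{beta}, the variety $P$ and some component of $\cM$ are generically finite over $\cJ$. Choose a point in the fibre product of their generic points over $\cJ$. Let $\Gamma$ be a resolution of singularities of its closure in $P\times_B\cM$. The projections
\[
P\xleftarrow{\ \pr_1\ }\Gamma\xrightarrow{\ \pr_2\ }\cM
\]
are generically finite maps between smooth spaces of dimension $2d$. The map $\pr_1$ is proper by \ref{proper}, and
\begin{equation}\label{eq:forms}
\pr_1^*\omega=\pr_2^*\beta^*\Omega.
\end{equation}

\emph{The two morphisms.} Pull back and trace give morphisms
\begin{align*}
u&:\ \nu_!1_P\to(\nu\pr_1)_!1_\Gamma=(f\pr_2)_!1_\Gamma\to f_!1_\cM,\\
u'&:\ (bf)_!1_\cM\to(bf)_*1_\cM\to(bf\pr_2)_*1_\Gamma=(b\nu)_*\pr_{1!}1_\Gamma\to(b\nu)_*1_P.
\end{align*}
Using \eqref{eq:parts}, form the composite
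\[
j_*E^{[d]}\to\ov b_!\,\ov\nu_!\,j_*1_P\to\ov b_!\,j_*\nu_!1_P\xrightarrow{\ u\ }\ov b_!\,j_*f_!1_\cM=\cK.
\]
The second arrow is the unit of the adjunction $(j^*,j_*)$ on $\ov B$. The last equality holds because $\ov f$ is proper. In the other direction, $u'$ and \eqref{eq:parts} give $j^*\cK\to E^{[d]}$, and hence $\cK\to j_*E^{[d]}$. The composite of the two morphisms is $j_*\theta$ for an endomorphism $\theta$ of $E^{[d]}$. We must show that $\theta$ is invertible.

\emph{The realization of $\theta$ is not zero.} Take fibres over a general complex point $D\in U^{(d)}$. The space $P_D$ is a disjoint union of $d!$ products of affine curves. Let $\widehat P_D$ be the corresponding union of products of elliptic curves. The stalk of the realization of $E^{[d]}$ is
\[
H^d_c(P_D)^\varepsilon=H^d(\widehat P_D)^\varepsilon=H^d(P_D)^\varepsilon,
\]
and after extending scalars to $\C$ it contains the class of the holomorphic form $\omega$. Put $\xi=\pr_{2*}\pr_1^*[\omega]\in H^d_c(\cM_D)$. By the projection formula,
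\[
\int_{P_D}\theta[\omega]\cup[\ov\omega]=\int_{\cM_D}\xi\cup\ov\xi.
\]
Choose smooth compactifications of $\cM_D$ and $\Gamma_D$ such that both projections extend, the first with values in $\widehat P_D$. By \eqref{eq:forms}, on each component of the compactification of $\cM_D$ which is dominated by $\Gamma_D$, the form $\beta^*\Omega$ is holomorphic and non-zero. There the image of $\xi$ is the class of a positive multiple of this form, and on the other components it is zero. Hence the integral on the right is not zero.

\emph{Conclusion.} The realization of $E^{[d]}$ is a sheaf placed in degree $d$. Away from the discriminant it is an absolutely irreducible local system, because its pull back to the ordered configuration space is the realization of $E^{\boxtimes d}$. So $\theta$ acts there by a scalar $c\ne0$. The sheaf is a summand of the direct image of a local system under $\sym$. It therefore has no local sections supported on the discriminant, and $\theta$ acts by $c$ everywhere. At each geometric point, $E^{[d]}$ is a summand of a sum of motives of products of elliptic curves. By \ref{conservative}, $\theta$ is invertible.
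\end{proof}

\begin{theorem}\label{wedge}
In the situation of \ref{setup}, let $L\in DM(\ov U)$ be the Artin motive of a character of finite order of $\pi_1(\ov U)$. Then
\[
\textstyle\bigwedge^d h_c(\ov U,\,j_*E\otimes L)=0.
\]
\end{theorem}
\begin{proof}
The character defines a torsor on $\ov U$ under a finite cyclic group. The sum of its $d$ pull backs to $\ov U^d$ descends to a torsor on $\ov U^{(d)}$. So $L^{\boxtimes d}=\sym^*L^{(d)}$, equivariantly for $\mathfrak S_d$, where $L^{(d)}$ is a summand of the motive of a finite \'etale cover. By \ref{facts}(3) and the projection formula,
\[
\textstyle\bigwedge^d h_c(\ov U,\,j_*E\otimes L)=h_c\big(\ov U^{(d)},\,j_*E^{[d]}\otimes L^{(d)}\big).
\]
By \ref{summand} this is a summand of $h_c(\ov U^{(d)},\cK\otimes L^{(d)})$, which vanishes by \ref{vanishing}.
\end{proof}

\begin{remark}
The realization of $h_c(\ov U,j_*E\otimes L)$ has rank $4g-2+2|Z|$. So the bound \eqref{eq:bound} is within $2$ of the best possible one.
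\end{remark}

\subsection{Elliptic surfaces}\label{sec:surfaces}

\begin{theorem}\label{main}
Let $Y\to\PP^1$ be a cyclic cover and $T\to Y$ an abelian cover of smooth projective curves. Then $h(S_T)$ is finite dimensional. The same holds for every smooth projective surface rationally dominated by $S_T$.
\end{theorem}
\begin{proof}
The second assertion follows from the first by \ref{kimura}. For the same reason we are free to enlarge the covers. Let $H$ be the Galois group of $T\to Y$.

\emph{Reduction to the case where $T\to Y$ is \'etale above $0$.} Write $\C(Y)=\C(x)(\varphi^{1/m})$, and let $k$ be the order of $\varphi$ at $0$. Choose an integer $l$ with $\gcd(k+lm,m|H|)=\gcd(k,m)$. Adjoining to $\C(x)$ an $m|H|$-th root of $x^{lm}\varphi$ gives a cyclic cover $Y'$ of $\PP^1$ which dominates $Y$. The map $Y'\to Y$ has ramification index $|H|$ above $0$. The compositum of $T$ and $Y'$ is abelian over $Y'$, and by Abhyankar's lemma it is \'etale over $Y'$ above $0$. We replace $Y$ by $Y'$ and $T$ by this compositum.

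\emph{Removing the known part.} Put $S=S_T$. The group $H\times\langle\iota\rangle$ acts on it. The quotient $S/\iota$ is birational to $T\times\PP^1$, so the $\iota$-invariant part of $h(S)$ is finite dimensional. The Picard variety of $S$ is that of $T$. Hence $CH^1(S)^-_\Q$ is finite dimensional, with non-degenerate intersection form. Splitting it off gives an $H$-equivariant decomposition
\[
h(S)^-=\LL^{\oplus r}\oplus M,\qquad \Hom(\LL,M)=\Hom(M,\LL)=0.
\]
It suffices to show that, for each character $\chi$ of $H$, some exterior power of the summand $M_\chi$ vanishes.

\emph{Comparison with the open surface.} Let $Z$ be the union of $Q-\{o\}$ and the ramification locus of $\chi$. It does not contain $o$, so we are in the situation of \ref{setup}. Let $L$ be the motive of $\chi$ on $\ov U$, and put $N=h_c(\ov U,j_*E\otimes L)$. Let $A\in DM(Y)$ be the part of the direct image of $1_S$ on which $H$ acts by $\chi$ and $\iota$ by $-1$. Then $A|_U=E\otimes L$ and $h_c(Y,A)=h(S)^-_\chi$. With $N'=h_c(\ov U,A)$, localization gives distinguished triangles
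\[
N'\to h(S)^-_\chi\to\bigoplus_{y\in Z}i_y^*A\to,\qquad\qquad i_o^!A\to N'\to N\to.
\]

Suppose that $y\in Z-Q$. The inertia group of $y$ acts trivially on the reduced fibre of $S$ over $y$, and $\chi$ is non-trivial on it. So $i_y^*A=0$.

Suppose that $y\in Q$. The fibre of $S$ over $y$ is then a disjoint union of singular fibres of $S\to T$, each a connected union of rational curves. The weight complex of such a curve is the sum of one copy of $1$, on which $\iota$ acts trivially, and of copies of $1[-1]$ and $\LL$. Hence $W(i_y^*A)$ is a sum of copies of $1[-1]$ and $\LL$. Dually, $W(i_o^!A)$ is a sum of copies of $\LL^{\otimes2}[1]$ and $\LL$. Therefore, in $K^b(CHM)$,
\[
\Hom\big(M_\chi,W(i_y^*A)\big)=0\quad(y\in Z),\qquad \Hom\big(W(i_o^!A),M_\chi\big)=0.
\]

By the first vanishing, the inclusion $M_\chi\to h(S)^-_\chi$ lifts to $W(N')$. By the second, the projection $W(N')\to h(S)^-_\chi\to M_\chi$ factors through $W(N)$. So $M_\chi$ is a summand of $W(N)$. The functor $W$ is symmetric monoidal, and $\bigwedge^dN=0$ by \ref{wedge}. We conclude that $\bigwedge^dM_\chi=0$.
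\end{proof}

\begin{corollary}\label{examples}
The following surfaces have finite dimensional motive.
\begin{enumerate}
\item The smooth projective models of $w^2=\varphi\, u(u-1)(u-\lambda)$, where $\lambda:Y\to\PP^1$ is any cyclic cover and $\varphi\in\C(Y)^\times$ is arbitrary.
\item The surfaces $S_T$ for which the monodromy group of $\lambda:T\to\PP^1$ has an abelian normal subgroup with cyclic quotient. This includes all $\lambda$ of degree at most $3$, all $\lambda$ of prime degree with solvable monodromy, and all Chebyshev and Latt\`es maps.
\item The elliptic modular surface of level $16$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1) take $\C(T)=\C(Y)(\sqrt\varphi)$. For (2) apply \ref{main} to the Galois closure of $\lambda$. In each of the listed cases the monodromy group consists of affine transformations of a finite abelian group, with linear parts in a cyclic group.

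For (3), the monodromy group $\Gamma$ of the Legendre family consists of the matrices $\left(\begin{smallmatrix}p&q\\r&s\end{smallmatrix}\right)\in SL_2(\Z)$ with $q,r$ even and $p\equiv s\equiv1\pmod4$. It contains $\Gamma(16)$. So the modular surface is $S_T$ for a Galois cover $T\to\PP^1$ with group $\Gamma/\Gamma(16)$. The residue of $q/2$ defines a homomorphism from this group to $\Z/4$. On its kernel, $q$ and $p-s$ are divisible by $8$ and $r$ is even. Multiplying out shows that any two such matrices commute modulo $16$, so (2) applies.
\end{proof}

\begin{corollary}
Let $S$ be any surface covered by \ref{main}. A correspondence in $CH^2(S\times S)_\Q$ which acts as zero on $H^0(S,\Omega^2_S)$ acts nilpotently on the Albanese kernel of $CH_0(S)_\Q$.
\end{corollary}
\begin{proof}
The Albanese kernel is the group of zero-cycles of the transcendental motive $t_2(S)$ \cite{KMP07}. The correspondence acts as zero on the transcendental part of $H^2(S,\Q)$. So it induces a homologically trivial endomorphism of $t_2(S)$, which is nilpotent by \ref{kimura}.
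\end{proof}

\begin{remark}\label{rem:nonabelian}
In \ref{examples}(1), let $\varphi$ be a very general function of large degree. The family of quadratic twists has large orthogonal monodromy \cite[Chapter 5]{Kat02}, so the Hodge group of the transcendental cohomology is the special orthogonal group. Since $p_g\ge2$, its Lie algebra has a component of type $(2,-2)$. As in \cite[\S7]{Del72}, the motive is then not of abelian type.
\end{remark}

\begin{remark}\label{rem:limits}
The hypothesis that $Y\to\PP^1$ is cyclic is used to attach to a single linear map $\phi$ on $Y$ a spectral curve over $\PP^1$. The hypothesis that $T\to Y$ is abelian makes $L^{(d)}$ a local system, so that it is constant along affine lines. The argument cannot be iterated as it stands, because the product formula \ref{product} is special to a family over $\PP^1$ with three singular fibres. In particular we do not obtain the conjecture for all solvable covers.
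\end{remark}

\end{document}
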